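\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{How many wavelengths does a ring with multiple origin--destination pairs need?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In routing and wavelength assignment on an undirected ring, each origin-destination pair receives a path and a color, and paths sharing an edge must have different colors. A $2$-approximation for the minimum number of colors has been known since 1994. It has remained open whether a smaller constant ratio can be guaranteed on all instances.

We give a deterministic polynomial-time $(4/3+\varepsilon)$-approximation, and we prove that the asymptotic integrality gap of the configuration relaxation is exactly $4/3$. The same approximation ratio holds for coloring circular-arc graphs. These bounds also improve Kumar's ratios $3/2+1/(2\mathrm e)$ and $1+1/\mathrm e$ for the two problems, which require randomization and a superlogarithmic optimum.
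\end{abstract}

\section{Introduction}\label{sec:intro}

\emph{Routing and wavelength assignment} is a basic allocation problem of all-optical networks. Each connection must be given a path and one wavelength to be used along the whole path, and connections that share a fiber need different wavelengths. The aim is to use as few wavelengths, or \emph{colors}, as possible. The ring is a standard topology for such networks, and it is the simplest one in which a connection has a choice of route.

The problem on rings has two classical versions. (1) Under \emph{fixed routing} the paths are prescribed. This is the problem of coloring circular-arc graphs \cite{tucker}. (2) Under \emph{free routing} the algorithm also decides which way each connection goes around the ring \cite{ru}. Both versions are NP-hard \cite{gjmp,ej}. Free routing has been harder to approximate, because a routing of small edge load may still consist of pairwise intersecting paths.

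Raghavan and Upfal \cite{ru} obtained ratio $2$ for free routing. Kumar \cite{kumar98} lowered the ratio to about $1.68$ on instances with a large optimum, and Cheng \cite{cheng} obtained guarantees that hold on all instances but tend to $2$. Is there a polynomial-time algorithm whose ratio is a constant smaller than $2$ on every instance? To our knowledge this question has stayed open, even for randomized algorithms. In this paper, we answer it affirmatively, with ratio $4/3+\varepsilon$. We also show that $4/3$ is exactly the asymptotic worst-case ratio between the optimum and its fractional relaxation.

\subsection{Ring Model}

The network is an undirected cycle $C$ with $n\ge3$ vertices. The input lists $k\ge1$ \emph{demands}. Demand $i$ has an origin-destination (OD) pair $(o_i,d_i)$ of distinct vertices, called its \emph{terminals}. Different demands may have the same OD pair. We identify $C$ and its paths with their edge sets, and write $\bar P=C\setminus P$. Two paths \emph{meet} if they share an edge. The \emph{load} of a family of paths at an edge is the number of its members containing that edge.

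Under free routing, both $o_i$-$d_i$ paths are \emph{admissible} for demand $i$. Under fixed routing, only one prescribed path is admissible. An admissible path always carries the label of its demand.

\begin{definition}[Assignment]
An \emph{assignment} gives each demand an admissible path and a color, so that paths of the same color do not meet. The minimum number of colors in an assignment is denoted by $\OPT$.
\end{definition}

\subsection{Fractional Assignments}

\begin{definition}[Configuration]
A \emph{configuration} is a set of pairwise edge-disjoint admissible paths belonging to distinct demands. It \emph{serves} these demands.
\end{definition}

Every color class of an assignment is a configuration. This leads to the \emph{configuration relaxation}
\begin{equation}\label{eq:lp}
W=\min\Big\{\sum_S x_S\ :\ \sum_{S\text{ serves }i}x_S=1\text{ for all }i\in[k],\quad x\ge0\Big\}.
\end{equation}
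Clearly $1\le W\le\OPT$. Under fixed routing, $W$ is the fractional chromatic number of the circular-arc graph.

\subsection{Rings with Fixed Routing}\label{sec:fixed}

Tucker \cite{tucker} showed that twice the maximum load is always enough colors. Karapetyan \cite{karapetyan} proved Tucker's conjecture that $3/2$ times the clique number is enough, which is the source of the ratio $3/2$ for this problem. Kumar \cite{kumar98,kumar01} rounded a fractional coloring at random and gave new colors to the paths that were missed. His algorithm has ratio $1+1/\mathrm e+o(1)\approx1.368$ when $\OPT=\omega(\log n)$. For a bounded optimum, we will use the following exact result.

\begin{theorem}\cite{gjmp}\label{thm:gjmp}
For every constant $K$, there is a polynomial-time algorithm that, under fixed routing, finds an assignment with at most $K$ colors or reports that none exists.
\end{theorem}

\subsection{Rings with Free Routing}\label{sec:free}

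For free routing, Kumar's randomized algorithm \cite{kumar98} has ratio $3/2+1/(2\mathrm e)+o(1)\approx1.684$, again when $\OPT=\omega(\log n)$. Cheng \cite{cheng} gave a deterministic algorithm whose ratio approaches $2$ as the largest number of pairwise crossing OD pairs grows. Combining it with Kumar's algorithm, she obtained a randomized ratio of $2-1/\Theta(\log n)$ on all instances. Our main theorem treats both versions of the problem.

\begin{theorem}[Main Result]\label{thm:main}
The following statements hold.
\begin{itemize}
\item Upper bound: under free routing, and also under fixed routing, a deterministic polynomial-time algorithm finds an assignment with at most
\[
\tfrac43W+O\big(W^{3/4}\log(2W)\big)
\]
colors. The implied constant is absolute; in particular, it does not depend on $n$ or $k$.
\item Lower bound: under free routing, there are instances with arbitrarily large $W$ and $\OPT=\frac43W$.
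\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
For every fixed $\varepsilon>0$, routing and wavelength assignment on undirected rings has a deterministic polynomial-time $(4/3+\varepsilon)$-approximation algorithm. So does circular-arc coloring.
\end{corollary}

Our starting point is the way Chen, Hu, Jing and Tang \cite{chjt} treat cycles in their work on the informational Braess' paradox. They reverse pairs of paths that together cover the cycle, and they reduce the travelers who use both of their paths to a symmetric arrangement of terminals. We carry out such a reduction on color classes in place of flows (Lemmas~\ref{lem:uncross} and~\ref{lem:gates}). Uncrossing of this kind also appears in earlier work on ring loading \cite{ssw} and on slot assignment \cite{ccs,cheng}. Here it allows us to view a fractional assignment as a fractional matching.

Two further ingredients are new. (1) We round a fractional matching so as to keep two thirds of its weight, while hitting one third of the members of prescribed families of edge sets (Theorem~\ref{thm:matching}). (2) We show that all but $2^{o(W)}$ demands can be postponed, at a cost of $o(W)$ colors (Lemma~\ref{lem:core}). The first ingredient gives the constant $4/3$. The second removes the assumption that the optimum is large compared with $\log n$.

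\subsection{Related Work}

The results closest to ours are those of Kumar and Cheng described in Subsections~\ref{sec:fixed} and~\ref{sec:free}. Better bounds are known for special families of fixed paths. When many paths are needed to cover the ring, the ratio approaches $1$ \cite{valencia,ck}. When no path contains another, the chromatic number is the fractional chromatic number rounded up \cite{nk}. Perfect circular-arc graphs can be colored optimally by a combinatorial algorithm \cite{chz}. List coloring of circular-arc graphs has recently been studied by Tao \cite{tao}.

Schrijver, Seymour and Winkler \cite{ssw} studied routings that minimize the maximum load, and we use their rounding along a sequence of pairwise crossing demands. Wilfong and Winkler \cite{ww} considered rings with a separate fiber in each direction.

Our matching procedure inserts at most two edges at a time. Such moves underlie the $(2/3-\varepsilon)$-approximations for maximum weight matching of Drake Vinkemeier and Hougardy \cite{dh} and of Pettie and Sanders \cite{ps}. We choose among the moves by an exponential potential, as in Spencer's balancing games \cite{spencer}. The proof of Lemma~\ref{lem:core} uses the view of ring coloring as a product of permutations, due to Garey et al.\ \cite{gjmp}.

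\paragraph{Organization.} Section~\ref{sec:pre} brings a fractional assignment into a normal form. Section~\ref{sec:lower} proves the lower bound of Theorem~\ref{thm:main}. Section~\ref{sec:upper} derives the upper bound and Corollary~\ref{cor:main} from the two ingredients above, which are proved in Appendices~\ref{app:matching} and~\ref{app:core}. Section~\ref{sec:conclude} lists some remaining questions.

\section{Preliminaries}\label{sec:pre}

The \emph{length} of a solution $x$ of \eqref{eq:lp} is $\sum_Sx_S\sum_{P\in S}|P|$.

\begin{proposition}\label{pro:lp}
An optimal solution of \eqref{eq:lp} that has polynomial support, and has minimum length among all optimal solutions, can be found in polynomial time.
\end{proposition}

\begin{proof}
We first compute $W$, and then minimize the length under the additional constraint $\sum_Sx_S=W$. By the equivalence of separation and optimization \cite{gls}, it suffices to separate over the duals of these two programs. In both cases this amounts to finding a configuration of maximum weight, given rational weights on the admissible paths.

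Besides the empty configuration, try each admissible path $P$ as a member. The other members must be subpaths of $\bar P$ belonging to other demands, and no demand has two paths inside $\bar P$. What remains is to find a maximum weight family of disjoint intervals, which is done by dynamic programming.
\end{proof}

Fix such a solution $x$. An admissible path is \emph{used} if it belongs to a configuration of positive weight. The next lemma is the counterpart, for colors, of the path-reversal step in \cite{chjt}.

\begin{lemma}\label{lem:uncross}
Under free routing, no two used paths $P,Q$ satisfy both $P\cup Q=C$ and $P\cap Q\ne\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $P\in S$ and $Q\in S'$ are such paths, where $x_S,x_{S'}>0$. Since they meet and cover $C$, they belong to different demands, and $S\ne S'$. We have $\bar Q\subsetneq P$ and $\bar P\subsetneq Q$. As $P$ meets both $Q$ and $\bar Q$, the configuration $S$ does not serve the demand of $Q$. Likewise, $S'$ does not serve the demand of $P$.

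Hence $(S\setminus\{P\})\cup\{\bar Q\}$ and $(S'\setminus\{Q\})\cup\{\bar P\}$ are configurations. Move weight $\min\{x_S,x_{S'}\}$ from $S$ to the first of them and from $S'$ to the second. The result is an optimal solution of smaller length, a contradiction.
\end{proof}

We will choose two distinct edges $e^+,e^-$ of $C$, called \emph{gates}. Deleting them leaves two paths, called \emph{sides}, and we orient each side from $e^+$ to $e^-$. A demand is
\begin{itemize}
\item \emph{crossing} if its terminals lie on different sides;
\item \emph{local} if it has only one used path, and this path lies within a side;
\item \emph{double} if it has only one used path, and this path contains both gates.
\end{itemize}
A crossing demand $i$ has an \emph{upper path} $\alpha_i\ni e^+$, which occupies a prefix of each side, and a \emph{lower path} $\beta_i\ni e^-$, which occupies a suffix of each side. It is \emph{split} if both paths are used. Local and double demands will always be routed on their used paths, which we also call local and double.

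\begin{lemma}\label{lem:gates}
We may assume that the gates have the following properties.
\begin{enumerate}
\item[(a)] Every demand is crossing, local or double.
\item[(b)] For some $m\ge0$, each side contains the terminals of exactly $m$ double demands.
\item[(c)] The split demands can be ordered so that, for every edge $h$ of a side, those with $h\in\alpha_i$ form a prefix or a suffix of the order.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider free routing, and choose $e^+$ arbitrarily. The complements of the used paths through $e^+$ are subpaths of $C\setminus\{e^+\}$. By Lemma~\ref{lem:uncross}, they pairwise meet. Hence they have a common edge, which we take as $e^-$; if there are no such paths, any other edge will do. No used path contains both gates, so (a) holds, and (b) holds with $m=0$.

If split demands $i,j$ had $\alpha_i\subsetneq\alpha_j$, then $\beta_i$ and $\alpha_j$ would contradict Lemma~\ref{lem:uncross}. Therefore, when the split demands are sorted by nondecreasing position of their terminals on one side, their positions on the other side are nonincreasing. This is the symmetric arrangement of \cite{chjt}, and it gives (c).

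Under fixed routing, (a) and (c) are trivial. We first make all terminals distinct. Replace each terminal vertex $v$ by a sequence of vertices: in clockwise order, one for each path that ends at $v$, followed by one for each path that starts at $v$. This does not change which paths meet. Choose $e^+$ arbitrarily, and let $h_1,\dots,h_s$ be the other edges in order. Among the complements of the paths through $e^+$, let $\mu(j)$ be the number lying wholly before $h_j$ minus the number lying wholly after $h_j$. Then $\mu(1)\le0\le\mu(s)$. Since terminals are distinct, $\mu(j+1)-\mu(j)\in\{0,1\}$. So $\mu(j)=0$ for some $j$, and $e^-=h_j$ satisfies (b).
\end{proof}

A configuration contains at most one path through any given edge. Consequently, there are at most $2W$ nonlocal demands, and the local paths have load at most $W$ at every edge. We also need two standard facts about intervals.

\begin{lemma}\label{lem:intervals}
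Let $\mathcal J$ be a family of subpaths of a side, with load $\ell(h)$ at edge $h$.
\begin{enumerate}
\item[(a)] $\mathcal J$ can be partitioned into two families, each with load at most $\lceil\ell(h)/2\rceil$ at every $h$.
\item[(b)] Suppose that each color of a pool is available on a suffix of the side, and that at least $\ell(h)$ colors are available at every $h$. Then $\mathcal J$ can be properly colored so that the color of each path is available on all its edges. The same holds with prefixes in place of suffixes.
\end{enumerate}
Both tasks can be carried out in polynomial time.
\end{lemma}

\begin{proof}
(a) The edge-path incidence matrix $A$ is an interval matrix, so it is totally unimodular. The system $\lfloor\ell/2\rfloor\le Ay\le\lceil\ell/2\rceil$, $0\le y\le1$ is satisfied by $y\equiv1/2$, and hence by an integral vector.

(b) Process the paths in order of their first edges. If the current path starts at $h$, then every earlier path that meets it contains $h$. So some color available at $h$ is not used by these paths, and this color is available on all later edges. For prefixes, reverse the orientation.
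\end{proof}

\section{Lower Bound Proof}\label{sec:lower}

Fix $t\ge1$, and let $C$ have vertices $0,1,\dots,6t-1$ in cyclic order. For $0\le j<t$, \emph{group} $j$ consists of three demands, with OD pairs
\[
(3j+s,\ 3t+3j+2-s),\qquad s=0,1,2.
\]
The terminals of two demands from different groups alternate around $C$. Their paths therefore meet, however they are routed.

Within a group, let $P_s$ be the path of demand $s$ that runs through increasing vertex numbers. Then $P_2\subsetneq P_1\subsetneq P_0$. For $s<s'$, the paths $\bar P_s$ and $P_{s'}$ form a configuration. No configuration serves all three demands, because $P_1$ meets both $P_2$ and $\bar P_2$, while $\bar P_1$ meets both $P_0$ and $\bar P_0$.

Thus each group needs exactly two colors of its own, and $\OPT=2t$. Every configuration serves at most two of the $3t$ demands, so $W\ge3t/2$. Giving weight $1/2$ to each of the three pairs in every group attains this bound. Hence $\OPT=\frac43W$, which proves the lower bound of Theorem~\ref{thm:main}.

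\section{Upper Bound Proof}\label{sec:upper}

Apart from lower-order terms and double demands, the algorithm works as follows.
\begin{itemize}
\item Reduction to a matching problem: a configuration has at most one upper path and at most one lower path. We regard it as an edge joining the two corresponding demands, and obtain a fractional matching of weight $W$ on $2W$ vertices.
\item Selection of configurations: we choose a matching of $2W/3$ configurations and give each of them one color. They also serve one third of the local paths through every edge.
\item Use of the unmatched demands: the other $2W/3$ vertices receive one color each. Each of these colors is still available on a suffix or a prefix of both sides. The suffixes have room for one third of the local load, and so do the prefixes.
\end{itemize}

We first state the two ingredients. To distinguish them from the edges of $C$, we call the edges of an auxiliary multigraph \emph{links}. A \emph{fractional matching} gives the links nonnegative weights that sum to at most $1$ at each vertex. For a vector $w$ on the links and a set $M$ of links, put $w(M)=\sum_{f\in M}w_f$.

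\begin{theorem}\label{thm:matching}
Let $x$ be a rational fractional matching in a loopless multigraph with $N\ge2$ vertices. Suppose that $q\ge1$ tests are given. Each is either a \emph{linear test}, namely a rational vector $w$ on the links with entries in $[-2,2]$, or a \emph{covering test}, namely a family $\mathcal F$ of pairwise disjoint sets of links with $x(F)=1$ for all $F\in\mathcal F$. Then one can find, in deterministic polynomial time, a matching $M$ such that
\[
w(M)\le\tfrac23\,w\cdot x+\xi
\qquad\text{and}\qquad
\big|\{F\in\mathcal F:F\cap M=\emptyset\}\big|\le\tfrac23|\mathcal F|+\xi
\]
for all the tests, where $\xi=O(\sqrt N\log(qN))$.
\end{theorem}

\begin{lemma}\label{lem:core}
One can find in polynomial time a set of at most $\exp\big(O(W^{1/4}\log(2W))\big)$ local demands, called the \emph{core}, with the following property. Every assignment for the nonlocal demands and the core, in which the core uses its local paths, can be extended in polynomial time to all demands with $O(W^{3/4})$ additional colors.
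\end{lemma}

Delete the local demands outside the core from the instance and from all configurations. We keep the weights $x_S$, so their sum is still $W$. By Lemma~\ref{lem:core}, it suffices to color the remaining demands.

\subsection{An Auxiliary Multigraph}

Call a configuration of positive weight \emph{ordinary} if it has no double path. There are $2m$ double demands, and no configuration serves two of them. So the ordinary configurations have total weight $W'=W-2m$.

Create a vertex for each crossing demand. If the ordinary configurations with no upper path have total weight $z>0$, create $\lceil z\rceil$ \emph{upper dummy} vertices. Divide each of these configurations into $\lceil z\rceil$ copies of equal weight, and attach one copy to each upper dummy. Then create \emph{lower dummy} vertices in the same way. For a dummy $v$, put $\alpha_v=\beta_v=\emptyset$.

Every ordinary configuration now has an \emph{upper end} and a \emph{lower end}, which are distinct vertices. We regard it as a link between them. These vertices and links are called ordinary as well. The weighted degrees of the ordinary vertices sum to $2W'$. Crossing demands have weighted degree $1$, and each of the two roundings adds less than one vertex. So the number $N'$ of ordinary vertices satisfies
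\begin{equation}\label{eq:vertices}
N'\le2W'+2.
\end{equation}
For each double demand, create two further vertices, and regard the configurations serving it as parallel links between them. The weights now form a fractional matching, still denoted by $x$, on at most $2W+2$ vertices.

For an ordinary vertex $v$, let $\tau_v^+$ and $\tau_v^-$ be the total weights of the links having $v$ as upper end and as lower end, respectively. For an edge $h$ of a side, define
\[
y_h^+(v)=\begin{cases}\tau_v^+&\text{if }h\notin\alpha_v,\\0&\text{otherwise,}\end{cases}
\qquad
y_h^-(v)=\begin{cases}\tau_v^-&\text{if }h\notin\beta_v,\\0&\text{otherwise.}\end{cases}
\]
Put $y_h^\pm(v)=0$ at the other vertices, and let $Y_h^\pm=\sum_vy_h^\pm(v)$. Let $\ell(h)$ be the load of the core at $h$.

\begin{lemma}\label{lem:room}
For every edge $h$ of a side, $\ell(h)\le Y_h^++m$ and $\ell(h)\le Y_h^-+m$.
\end{lemma}

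\begin{proof}
The configurations containing a local path through $h$ have total weight $\ell(h)$. If such a configuration is ordinary, then its upper path, if it has one, avoids $h$. These configurations have total weight at most $Y_h^+$. Otherwise it contains a double path avoiding $h$, whose terminals must lie on the side of $h$. By Lemma~\ref{lem:gates}(b), these configurations have total weight at most $m$. The second inequality is symmetric.
\end{proof}

We apply Theorem~\ref{thm:matching} with the following tests:
\begin{enumerate}
\item the linear test that equals $-1$ on ordinary links and $0$ elsewhere;
\item for each edge $h$ of a side and each sign, the linear test that gives a link with ends $u,v$ the value $y_h^\pm(u)+y_h^\pm(v)$;
\item for each edge $h$ of a side, the covering test $\{F_i: i\text{ is a core demand whose path contains }h\}$, where $F_i$ is the set of links serving $i$.
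\end{enumerate}
A test $w$ of the second kind satisfies $w\cdot x\le Y_h^\pm$. In a test of the third kind, each set has weight $1$, and the sets are disjoint because a configuration has at most one path through $h$.

Two edges of a side give the same tests unless a terminal of a remaining demand lies between them. Keeping only distinct tests, we have $\log q=O(W^{1/4}\log(2W))$, and therefore
\[
\xi=O\big(W^{3/4}\log(2W)\big).
\]
Let $M$ be the resulting matching, $M'$ its set of ordinary links, and $U$ the set of unmatched ordinary vertices. Call a core path \emph{left over} if it belongs to no configuration of $M$, and let $\ell'(h)$ be the load of the left-over paths. The three kinds of tests give
\begin{equation}\label{eq:tests}
|M'|\ge\tfrac23W'-\xi,\qquad
\sum_{v\in U}y_h^\pm(v)\ge\tfrac13Y_h^\pm-\xi,\qquad
\ell'(h)\le\tfrac23\ell(h)+\xi.
\end{equation}

\subsection{The Assignment}

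We first decide how to route the unmatched crossing demands.

\begin{lemma}\label{lem:orient}
One can partition $U$ into $U^+$ and $U^-$ so that $\alpha_v$ is admissible for each demand $v\in U^+$, $\beta_v$ is admissible for each demand $v\in U^-$, and, for every edge $h$ of a side,
\[
|\{v\in U^+:h\notin\alpha_v\}|\ge\sum_{v\in U}y_h^+(v)-1,\qquad
|\{v\in U^-:h\notin\beta_v\}|\ge\sum_{v\in U}y_h^-(v)-1.
\]
\end{lemma}

\begin{proof}
A vertex of $U$ that is not a split demand has $\tau_v^-=0$ or $\tau_v^+=0$. Put it in $U^+$ in the first case and in $U^-$ in the second. In each inequality, it contributes at least as much to the left-hand side as to the sum on the right.

List the split demands of $U$ as $v_1,\dots,v_s$ in the order of Lemma~\ref{lem:gates}(c). Let $\sigma_j=\tau^+_{v_1}+\dots+\tau^+_{v_j}$ and $\sigma_0=0$. Put $v_j$ in $U^+$ if $\lfloor\sigma_j\rfloor>\lfloor\sigma_{j-1}\rfloor$, and in $U^-$ otherwise. In any consecutive part of the list, the number of members of $U^+$ differs from the sum of the values $\tau^+_v$ by less than $1$. The same holds for $U^-$ and $\tau_v^-=1-\tau_v^+$. By Lemma~\ref{lem:gates}(c), each of the conditions $h\notin\alpha_v$ and $h\notin\beta_v$ selects a consecutive part.
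\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Give each configuration of $M$ its own color. If a local demand is served by several of them, keep it in just one. A nonlocal demand is served at most once, because $M$ is a matching. Give each unserved double demand its own color. So far, $|M'|+2m$ colors have been used.

Next give each $v\in U$ its own color, with path $\alpha_v$ if $v\in U^+$ and $\beta_v$ if $v\in U^-$. The color of a dummy carries no path. The \emph{upper pool} consists of the colors of $U^+$ together with $\lceil m/3+2\xi\rceil+2$ fresh colors. The \emph{lower pool} consists of the colors of $U^-$ together with equally many other fresh colors. On both sides, each color of the upper pool is available on a suffix, and each color of the lower pool is available on a prefix.

By Lemma~\ref{lem:orient}, inequalities \eqref{eq:tests} and Lemma~\ref{lem:room}, the number of colors of either pool that are available at $h$ is at least
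\[
\big(\tfrac13Y_h^\pm-\xi-1\big)+\big(\tfrac m3+2\xi+2\big)\ \ge\ \tfrac13\ell(h)+\xi+1\ \ge\ \lceil\ell'(h)/2\rceil.
\]
On each side, divide the left-over paths into two families by Lemma~\ref{lem:intervals}(a). By Lemma~\ref{lem:intervals}(b), we can color one family from the upper pool and the other from the lower pool.

All nonlocal demands and all core demands are now served. Since $|U|=N'-2|M'|$, it follows from \eqref{eq:vertices} and \eqref{eq:tests} that the number of colors is at most
\[
N'-|M'|+2m+\tfrac23m+O(\xi+1)\ \le\ \tfrac43W'+\tfrac83m+O(\xi+1)\ =\ \tfrac43W+O(\xi+1).
\]
Lemma~\ref{lem:core} extends the assignment to all demands. Every step is deterministic and takes polynomial time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
There is a constant $W_0=W_0(\varepsilon)$ such that, whenever $W\ge W_0$, the algorithm of Theorem~\ref{thm:main} uses at most $(4/3+\varepsilon)W\le(4/3+\varepsilon)\OPT$ colors. If $W<W_0$, the same theorem bounds $\OPT$ by a constant $K=K(\varepsilon)$, and we solve the instance exactly.

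Under fixed routing, apply Theorem~\ref{thm:gjmp} with $1,\dots,K$ colors. Under free routing, fix an edge of $C$. A routing is determined by the set of demands sent through this edge, and in an optimal assignment this set has at most $K$ members. Enumerate these $O(k^K)$ sets, and treat each resulting routing as fixed.
\end{proof}

\section{Concluding Remark}\label{sec:conclude}

We have obtained ratio $4/3+\varepsilon$ for wavelength assignment on undirected rings, with free or fixed routing. For free routing, no smaller constant can be proved by comparison with the configuration relaxation. This is a statement about the relaxation, and it does not exclude a better algorithm. Indeed, the fractional solutions in Section~\ref{sec:lower} violate the odd-set inequalities of the matching polytope, so it is natural to ask what these inequalities would gain. For fixed routing, we do not claim that $4/3$ is the exact integrality gap.

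It would also be interesting to extend the method to rings with a separate fiber in each direction \cite{ww}, and to demands that need several consecutive slots \cite{ccs}. In both settings the exchange in Lemma~\ref{lem:uncross} needs a replacement.

\appendix

\section{The Proof of Theorem~\ref{thm:matching}}\label{app:matching}

Delete the links of weight zero. We may assume that the weights sum to exactly $1$ at every vertex. To arrange this, add a disjoint copy of the weighted multigraph, and join each deficient vertex to its copy by a link of the missing weight. Extend the linear tests by zero, and discard the new links from the final matching. This only doubles $N$. For distinct vertices $u,v$, let $x_{uv}$ be the total weight of the links between them.

We will define local moves on matchings, each with a nonnegative rate. Every link $f$ will be inserted at total rate $2x_f$, and every matched link will be removed at total rate $3$. To keep removals this rare, a matched link must often be replaced by two links at once. For the covering tests, however, the two new links should seldom lie in the same set. The first lemma reconciles these requirements.

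\begin{lemma}\label{lem:pairing}
Let $0<a\le1$. Let $p,p'$ be nonnegative vectors on a finite set $T$, each with sum $1-a$, such that $p_t+p'_t\le1$ for all $t$. Put
\[
b_t=\frac{p_tp'_t}{8a(1-p_t)},\qquad b'_t=\frac{p_tp'_t}{8a(1-p'_t)}.
\]
One can find in polynomial time a nonnegative $T\times T$ matrix $\pi$ with zero diagonal such that:
\begin{enumerate}
\item[(a)] row $s$ has sum at most $p_s$, and column $t$ has sum at most $p'_t$;
\item[(b)] the sum of all entries is at least $1-2a$;
\item[(c)] $\sum_{s,t}\pi(s,t)\phi_s\psi_t\le(p\cdot\phi)(p'\cdot\psi)+b\cdot\phi+b'\cdot\psi$ for all $\phi,\psi\in[0,1]^T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The denominators are positive, since $p_t,p'_t\le1-a$. Build a flow network with a source, a sink, and nodes $r_t,\hat r_t,c_t,\hat c_t$ for $t\in T$. For each $t$, add the arcs
\[
\text{source}\to r_t,\qquad c_t\to\text{sink},\qquad r_t\to\hat r_t,\qquad\hat c_t\to c_t,
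\]
with capacities $p_t$, $p'_t$, $b_t$, $b'_t$, respectively. For all $s\ne t$, add an arc $r_s\to c_t$ of capacity $p_sp'_t$, and arcs $\hat r_s\to c_t$ and $r_s\to\hat c_t$ of infinite capacity.

Decompose a maximum flow into paths, and let $\pi(s,t)$ be the amount passing through $r_s$ and $c_t$. The diagonal is zero and (a) holds. The three terms on the right of (c) bound the contributions of the flow on direct arcs, through the nodes $\hat r_s$, and through the nodes $\hat c_t$.

For (b), consider a cut of finite capacity. Let $A$ be the set of $s$ with $r_s$ on the source side, and $B$ the set of $t$ with $c_t$ on the sink side. Put $\kappa=\sum_{t\in A\cap B}p_tp'_t$. Let $\sigma$ be the total capacity of the cut arcs of the forms $r_t\to\hat r_t$ and $\hat c_t\to c_t$. The capacity of the cut is
\[
\big(1-a-p(A)\big)+\big(1-a-p'(B)\big)+p(A)p'(B)-\kappa+\sigma.
\]
By the max-flow min-cut theorem, it therefore suffices to prove
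\begin{equation}\label{eq:cut}
\big(1-p(A)\big)\big(1-p'(B)\big)+\sigma\ge\kappa.
\end{equation}
This is clear if $A\cap B=\emptyset$, so assume otherwise. Since no infinite arc is cut, each $t\in A\cap B$ contributes $b_t$ to $\sigma$ if $|B|\ge2$, and contributes $b'_t$ if $|A|\ge2$.

\smallskip
\noindent{\bf Case 1.} $A=B=\{t\}$. Then $(1-p_t)(1-p'_t)\ge p_tp'_t$, because $p_t+p'_t\le1$.

\smallskip
\noindent{\bf Case 2.} Exactly one of $A,B$ is a singleton. By symmetry, let $B=\{t\}$. Then $\kappa=p_tp'_t\le1/4$. By the arithmetic-geometric mean inequality, the left-hand side of \eqref{eq:cut} is at least
\[
a(1-p'_t)+\frac{\kappa}{8a(1-p'_t)}\ge\sqrt{\kappa/2}\ge\kappa.
\]

\noindent{\bf Case 3.} $|A|,|B|\ge2$. The left-hand side of \eqref{eq:cut} is at least $a^2+\kappa/(4a)$, so it suffices to show $(4a-1)\kappa\le4a^3$. This is clear for $a\le1/4$. Otherwise, $\kappa\le p(A)p'(B)\le(1-a)^2$ gives
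\[
(4a-1)\kappa\le(4a-1)(1-a)^2=4a^3-(3a-1)^2\le4a^3.\qedhere
\]
\end{proof}

For each pair of adjacent vertices $u,v$, fix a matrix $\pi_{uv}$ by applying Lemma~\ref{lem:pairing} to the set $T$ of all other vertices, with $a=x_{uv}$, $p_t=x_{ut}$ and $p'_t=x_{vt}$. The hypotheses hold because every vertex has weighted degree $1$.

Let $M$ be a matching. To \emph{insert} one link, or two disjoint links, means to remove all links of $M$ that share a vertex with them, and then to add them. If a link of $M$ is itself inserted, it counts as both removed and added. The moves at $M$ are as follows.
\begin{itemize}
\item \emph{Pair moves.} Let $g\in M$ have ends $u,v$. Let $f$ be a link with ends $u,s$ and $f'$ a link with ends $v,t$, where $u,v,s,t$ are distinct. There is a move \emph{centered at} $g$ that inserts $f$ and $f'$, with rate
\[
\pi_{uv}(s,t)\,\frac{x_f}{x_{us}}\,\frac{x_{f'}}{x_{vt}}.
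\]
Moves with different centers are regarded as different.
\item \emph{Single moves.} By Lemma~\ref{lem:pairing}(a), the pair moves with a given center insert a link $f$ at total rate at most $x_f$. At most two centers touch $f$. We add a move that inserts $f$ alone, with the rate that makes the total insertion rate of $f$ exactly $2x_f$.
\item \emph{Deletions.} Let $g\in M$ have ends $u,v$. The links incident with $u$ or $v$ have total weight $2-x_{uv}$, and every pair move centered at $g$ inserts two of them. By Lemma~\ref{lem:pairing}(b), the moves above remove $g$ at total rate at most
\[
2(2-x_{uv})-(1-2x_{uv})=3.
\]
We add a move that only deletes $g$, with the rate that makes the total removal rate of $g$ exactly $3$.
\end{itemize}
There are polynomially many moves. Their total rate is at most $2\sum_fx_f+3|M|\le3N$. Each move adds at most two links and removes at most four.

For a function $Z$ on matchings, its \emph{drift} $\mathcal DZ(M)$ is the sum, over all moves at $M$, of the rate of the move times the change in $Z$. By construction, every vector $w$ on the links satisfies
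\begin{equation}\label{eq:linear}
\mathcal Dw(M)=2\,w\cdot x-3\,w(M).
\end{equation}

Now let $F$ be a set of links with $x(F)=1$. Let $I_F(M)=1$ if $M\cap F=\emptyset$, and $I_F(M)=0$ otherwise. For a link $g\notin F$, let $\gamma_F(g)$ be the total rate of the pair moves centered at $g$ that insert two links of $F$. This number is the same for all matchings containing $g$. For $g\in F$, put $\gamma_F(g)=0$.

\begin{lemma}\label{lem:cover}
We have $\gamma_F\cdot x\le1/2$, and every matching $M$ satisfies
\[
\mathcal DI_F(M)\le3-5I_F(M)+\gamma_F(M).
\]
\end{lemma}

\begin{proof}
If $M$ contains a link $g\in F$, then $I_F$ can increase only when $g$ is removed, so its drift is at most $3$. If $M\cap F=\emptyset$, then the moves inserting at least one link of $F$ have total rate $2x(F)-\gamma_F(M)$, so the drift is $-2+\gamma_F(M)$. This proves the drift inequality.

Let $x^F_{uv}$ be the total weight of the links of $F$ between $u$ and $v$, and put $\delta_u=\sum_vx^F_{uv}$. Then $\sum_u\delta_u=2$. For adjacent $u,v$, apply Lemma~\ref{lem:pairing}(c) with $\phi_s=x^F_{us}/x_{us}$ and $\psi_t=x^F_{vt}/x_{vt}$, where $0/0=0$. For a link $g\notin F$ with ends $u,v$, this gives
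\[
\gamma_F(g)\le\delta_u\delta_v+\frac1{8x_{uv}}\sum_{t\ne u,v}\left(\frac{x^F_{ut}\,x_{vt}}{1-x_{ut}}+\frac{x^F_{vt}\,x_{ut}}{1-x_{vt}}\right).
\]
Multiply by $x_g$ and sum over $g\notin F$. Since $\delta_u\delta_v\le(\delta_u^2+\delta_v^2)/2$, the first term contributes
\[
\sum_{\{u,v\}}(x_{uv}-x^F_{uv})\,\delta_u\delta_v\le\frac12\sum_u\delta_u^2(1-\delta_u)\le\frac18\sum_u\delta_u=\frac14.
\]
Since $\sum_{v\ne u,t}x_{vt}=1-x_{ut}$, the remaining terms contribute at most
\[
\frac18\sum_u\ \sum_{t\ne u:\,x_{ut}<1}\frac{x^F_{ut}}{1-x_{ut}}\sum_{v\ne u,t}x_{vt}\le\frac18\sum_u\delta_u=\frac14.\qedhere
\]
\end{proof}

The next lemma turns drift inequalities into a deterministic algorithm.

\begin{lemma}\label{lem:descent}
Let $Z_1,\dots,Z_s$ be rational-valued functions on matchings that are computable in polynomial time. Suppose that $Z_j(\emptyset)=O(N)$, that every move changes $Z_j$ by at most $12$, and that $\mathcal DZ_j(M)\le-3Z_j(M)$ whenever $Z_j(M)\ge0$. Then one can find in polynomial time a matching $M$ with $Z_j(M)\le O(\sqrt N\log(sN))$ for all $j$.
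\end{lemma}

\begin{proof}
Put $R=3N$, $\eta=1/(12\sqrt R)$ and $\Phi(M)=\sum_j\exp(\eta Z_j(M))$. Obtain a random matching $\tilde M$ from $M$ by choosing each move with probability equal to its rate divided by $R$, and doing nothing with the remaining probability.

The change in $\eta Z_j$ has absolute value at most $1/\sqrt R\le1$. If $\eta Z_j(M)\ge1$, its expectation is at most $-3/R$. Since $\mathrm e^y\le1+y+y^2$ for $|y|\le1$, the $j$th term of $\Phi$ is then multiplied in expectation by at most $1-2/R$. If $\eta Z_j(M)<1$, the new value of this term is at most $\mathrm e^2<8$. Hence
\[
\mathbb E\,\Phi(\tilde M)\le(1-2/R)\,\Phi(M)+8s.
\]
By evaluating $\Phi$ to additive accuracy $1/2$ at every possible $\tilde M$, we find one with $\Phi(\tilde M)\le(1-2/R)\Phi(M)+9s$.

Start from the empty matching, where $\Phi\le s\exp(O(\sqrt N))$. After $O(N^{3/2})$ such steps we have $\Phi\le5sR$. Then $Z_j(M)\le\eta^{-1}\ln(5sR)$ for all $j$.
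\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
For a covering test $\mathcal F$, put $I_{\mathcal F}=\sum_{F\in\mathcal F}I_F$ and $\gamma_{\mathcal F}=\sum_{F\in\mathcal F}\gamma_F$. The members of $\mathcal F$ are disjoint, and the pair moves with a given center have total rate at most $1$. So $\gamma_{\mathcal F}$ has entries in $[0,1]$, and we add it to the linear tests.

For each linear test $w$ and each covering test $\mathcal F$, define
\[
Z_w(M)=w(M)-\tfrac23\,w\cdot x,\qquad
Z_{\mathcal F}(M)=I_{\mathcal F}(M)-\tfrac12\gamma_{\mathcal F}(M)-\tfrac15\big(3|\mathcal F|-\gamma_{\mathcal F}\cdot x\big).
\]
By \eqref{eq:linear}, $\mathcal DZ_w=-3Z_w$. By \eqref{eq:linear} and Lemma~\ref{lem:cover},
\[
\mathcal DZ_{\mathcal F}(M)\le3|\mathcal F|-5I_{\mathcal F}(M)+\gamma_{\mathcal F}(M)-\gamma_{\mathcal F}\cdot x+\tfrac32\gamma_{\mathcal F}(M)=-5Z_{\mathcal F}(M).
\]
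A move changes at most six links, so it changes $Z_w$ by at most $12$ and $Z_{\mathcal F}$ by at most $9$. All these functions are $O(N)$ at the empty matching, because $|\mathcal F|\le\sum_fx_f=N/2$.

Lemma~\ref{lem:descent}, applied to at most $2q$ functions, gives a matching $M$ at which all of them are at most some $\xi_0=O(\sqrt N\log(qN))$. This settles the linear tests. For a covering test, we combine the bounds on $Z_{\mathcal F}$ and $Z_{\gamma_{\mathcal F}}$ with the inequality $\gamma_{\mathcal F}\cdot x\le|\mathcal F|/2$ from Lemma~\ref{lem:cover}:
\[
I_{\mathcal F}(M)\le\tfrac35|\mathcal F|+\big(\tfrac13-\tfrac15\big)\,\gamma_{\mathcal F}\cdot x+\tfrac32\xi_0\le\tfrac23|\mathcal F|+\tfrac32\xi_0.
\]
The theorem follows with $\xi=\frac32\xi_0$.
\end{proof}

\section{The Proof of Lemma~\ref{lem:core}}\label{app:core}

Put $r=\lceil W\rceil$ and $\Delta=\lceil W^{3/4}\rceil$. Number the edges of each side consecutively. For edges $p\le q$ of one side, let $[p,q]$ be the subpath with first edge $p$ and last edge $q$, and let $\nu(p,q)\le W$ be the number of local paths containing it.

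\begin{definition}[Good subpath]\label{def:good}
The subpath $[p,q]$ is \emph{good} if $p=q$, or if there are edges $p=p_0<p_1<\dots<p_{r+2}=q$ with $\nu(p_{t-1},p_t)\le\nu(p,q)+\Delta$ for all $t\in[r+2]$.
\end{definition}

The terminals of the nonlocal demands cut the sides into at most $4W+2$ \emph{segments}. However a nonlocal demand is routed, its path either contains a given segment or does not meet it. In each segment, \emph{mark} an edge at which the load of the local paths is largest.

\begin{lemma}\label{lem:pieces}
The segments can be partitioned in polynomial time into a total of $\exp\big(O(W^{1/4}\log(2W))\big)$ good subpaths, called \emph{pieces}, so that each marked edge is a piece by itself.
\end{lemma}

\begin{proof}
First separate the marked edges, which cuts each segment into at most three parts. Treat a part $[p,q]$ with $p<q$ as follows. Set $p_0=p$. As long as possible, let $p_t$ be the first edge with $p_{t-1}<p_t\le q$ and $\nu(p_{t-1},p_t)\le\nu(p,q)+\Delta$.

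If $p_{r+2}$ is defined, then replacing it by $q$ shows that $[p,q]$ is good. Otherwise the sequence stops at some $p_s$ with $s\le r+1$. We then divide $[p,q]$ into
\[
[p_0,p_1-1],\ \dots,\ [p_{s-1},p_s-1],\ [p_s,q],
\]
and treat these parts recursively. By the choice of the $p_t$, each new part is a single edge or is contained in more than $\nu(p,q)+\Delta$ local paths. Thus the recursion has depth at most $W/\Delta+1$, and it produces at most $3(4W+2)(r+2)^{W/\Delta+1}$ pieces. There are also at most $n$ pieces, so the running time is polynomial.
\end{proof}

The core consists of the local demands whose paths contain the first or last edge of some piece. Each piece accounts for at most $2W$ of them, so the core has the claimed size. Every other local path lies strictly between the first and last edges of one piece. We call it an \emph{inner path} of that piece.

\begin{lemma}\label{lem:extend}
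Given an assignment for the nonlocal demands and the core, the inner paths of any one piece can be colored in polynomial time with at most $5\Delta+4$ additional colors.
\end{lemma}

\begin{proof}
Let the piece be $[p,q]$ with $p<q$, and let $p_0,\dots,p_{r+2}$ be as in Definition~\ref{def:good}. A colored path that meets the piece either contains all of it, or is a local path containing exactly one of $p,q$. Paths of the latter kind are called \emph{boundary paths}.

Let $\Gamma$ be the set of colors of the given assignment that do not appear on paths containing the whole piece. All boundary paths have colors in $\Gamma$. Consider the marked edge of the segment containing the piece. All local paths through this edge are in the core, so they have distinct colors. These colors also differ from those of the nonlocal paths containing the segment, so at most $\nu(p,q)$ of them lie outside $\Gamma$. By the choice of the marked edge, the inner and boundary paths together have load at most $|\Gamma|$ on the piece.

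Keep the colors of the boundary paths through $p$, ignore those through $q$, and color the inner paths greedily from $\Gamma$ in order of their first edges. This gives a proper coloring $A$. In the same way, starting from $q$ and proceeding backwards, we obtain a proper coloring $B$. We will pass from $A$ to $B$ one transposition at a time.

At most $r$ inner paths contain $p_{r+1}$, and both $A$ and $B$ are injective on them. Correcting their colors one at a time, we find permutations $\theta_1,\dots,\theta_r$ of $\Gamma$, each a transposition or the identity, such that $\theta_r\circ\dots\circ\theta_1\circ A$ agrees with $B$ on these paths. Define proper colorings of the inner paths by
\[
A_0=A,\qquad A_t=\theta_t\circ A_{t-1}\quad(t\in[r]),\qquad A_{r+1}=B.
\]
An inner path $P$ has \emph{index} $t$ if its first edge $h$ satisfies $p_t<h\le p_{t+1}$. We then give it the tentative color $A_t(P)$.

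Call an inner or boundary path \emph{long} if it contains both $p_{t-1}$ and $p_t$ for some $t$. For each $t$, there are at most $\Delta$ such paths. We discard inner paths in three steps.

\smallskip
\noindent{\bf Step 1.} Discard all long inner paths. A long path through an edge of $[p_t,p_{t+1}]$ contains one of $[p_{t-1},p_t]$, $[p_t,p_{t+1}]$ and $[p_{t+1},p_{t+2}]$. So the discarded paths have load at most $3\Delta$. Every remaining inner path through $p_t$ has index $t-1$, and lies strictly between $p_{t-1}$ and $p_{t+1}$.

\smallskip
\noindent{\bf Step 2.} For each $t\in[r]$, discard the remaining inner paths through $p_t$ whose tentative colors are moved by $\theta_t$. There are at most two for each $t$, so these paths have load at most $4$. Now every remaining inner path $P$ through $p_t$, where $t\in[r+1]$, satisfies $A_{t-1}(P)=A_t(P)$.

The tentative coloring is proper on the remaining inner paths. Indeed, let two of them meet. If their indices are equal, they are colored by the same $A_t$. Otherwise, their indices are $t-1$ and $t$ for some $t$, and the first path contains $p_t$. So both colors agree with $A_t$.

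\smallskip
\noindent{\bf Step 3.} A long boundary path contains $[p_0,p_1]$ or $[p_{r+1},p_{r+2}]$, so there are at most $2\Delta$ of them. Discard every remaining inner path whose tentative color is the color of one of them. Since the tentative coloring is proper, these discarded paths have load at most $2\Delta$.

\smallskip
It remains to check the boundary paths that are not long. Such a path through $p$ ends before $p_1$. It therefore meets only inner paths of index $0$, which are colored by $A$. Such a path through $q$ starts after $p_{r+1}$. A remaining inner path that meets it has index $r+1$ or contains $p_{r+1}$, so its color agrees with $B$. In neither case is there a conflict.

The discarded paths have load at most $5\Delta+4$. By Lemma~\ref{lem:intervals}(b), this many new colors suffice for them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Apply Lemma~\ref{lem:extend} to every piece. Inner paths of different pieces do not meet, so the same $5\Delta+4=O(W^{3/4})$ additional colors can be used for all pieces.
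\end{proof}

\end{document}
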